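\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bH}{\mathbf H}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hu}{\hat u}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic cones of self-shrinking ends]
{The asymptotic cones of self-shrinking ends of the mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a regular cone, of any dimension and codimension, to be the asymptotic cone of an end of a self-shrinker. The condition is Borel summability of the formal solution determined by the cone, and the end is then the Borel sum. All isoparametric and all homogeneous cones satisfy it. We also prove a converse to the existence theorem of Chang and Spruck: a quadratic cone carries a self-shrinking end only if it is isoparametric. The same holds for algebraic cones of any degree in $\R^3$ that have no inflectional tangency with the complex null cone.
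\end{abstract}

\maketitle

\section{Introduction}

A submanifold $\Sigma^n\subset\R^N$ is a self-shrinker if the family $\sqrt{-t}\,\Sigma$, $t<0$, moves by mean curvature. In terms of the mean curvature vector $\bH$ and the position vector $X$, this means
\begin{equation}\label{shr}
\bH=-\tfrac12X^\perp .
\end{equation}
Self-shrinkers are the models for singularities of the flow, by Huisken's monotonicity formula \cite{Hu}. Let $\Gamma^{n-1}\subset\Sp^{N-1}$, $n\ge2$, be a smooth closed submanifold and let $C=\{r\theta:r>0,\ \theta\in\Gamma\}$. We say that $C$ \emph{carries a self-shrinking end} if there is a self-shrinker $\Sigma$, defined outside a ball, such that $\lambda\Sigma\to C$ smoothly and with multiplicity one away from the origin as $\lambda\to0$. Wang \cite{W} proved that such an end is unique. See Bernstein \cite{B} for another proof and Khan \cite{K} for higher codimension.

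Existence is less well understood, because it requires running the flow backward from $C$. Kleene and M\o ller \cite{KM} constructed the ends asymptotic to rotationally symmetric cones. Chang and Spruck \cite{CS} did so whenever $\Gamma$ is an isoparametric hypersurface. They also proved Gevrey regularity of order two at infinity, and continued the end as a radial graph past the minimal leaf of the isoparametric family. More recent work treats the bi-rotational ends in detail \cite{P}, and rotational ends for other curvature speeds \cite{ABS}. In all these cases \eqref{shr} reduces to an ordinary differential equation. Gluing constructions such as \cite{KKM} produce other asymptotic cones, but there the cone is not prescribed.

In this paper we replace the isoparametric hypothesis by a condition that is both necessary and sufficient. We write an end as a normal graph
\begin{equation}\label{graph}
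\Sigma=\{r(\theta+u(r^2,\theta)):r>r_0,\ \theta\in\Gamma\},
\end{equation}
where $u(z,\cdot)$ is a normal field of $\Gamma$ in the sphere. For every $\Gamma$, equation \eqref{shr} has a unique formal solution $\sum_{k\ge1}a_k(\theta)z^{-k}$. The $a_k$ are universal polynomials in the second fundamental form of $\Gamma$ and its covariant derivatives, given by the recursion \eqref{rec} below. The Borel transform of the formal solution is
\[
\hu(\zeta,\theta)=\sum_{k\ge0}a_{k+1}(\theta)\frac{\zeta^k}{k!}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $C$ be the cone over a smooth closed submanifold $\Gamma\subset\Sp^{N-1}$. The following are equivalent.
\begin{enumerate}
\item[(i)] $C$ carries a self-shrinking end.
\item[(ii)] The series $\hu$ converges in $C^2(\Gamma)$ for small $\zeta$ and continues analytically along $[0,\infty)$, with $\|\hu(\zeta)\|_{C^2}\le Ke^{K\zeta}$ there for some $K$.
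\item[(iii)] There is $K$ such that for all $k\ge0$,
\[
\Big\|\sum_{j=0}^k\binom kj\frac{a_{j+1}}{4^jj!}\Big\|_{C^2(\Gamma)}\le Ke^{K\sqrt k}.
\]
\end{enumerate}
If they hold, then $\Gamma$ is real analytic, $\hu$ is holomorphic in the half-plane $\re\zeta>-\frac14$, and the end is given for large $z$ by
\begin{equation}\label{laplace}
u(z,\theta)=\int_0^\infty e^{-z\zeta}\,\hu(\zeta,\theta)\,d\zeta .
\end{equation}
The number $\frac14$ cannot be replaced by a larger one.
\end{theorem}

Formula \eqref{laplace} contains the uniqueness theorem. It also shows that the part of the end lying over a ray of $C$ can be computed from the infinite jet of $\Gamma$ at one point. Moreover $|a_k|\le K_\e(4+\e)^kk!$ for all $\e>0$. This is a Gevrey bound of the order found in \cite{CS}, now valid for every end and with the best constant. Isoparametric hypersurfaces satisfy the conditions of the theorem, and so do all orbits of closed subgroups of $O(N)$ (Proposition \ref{iso}).

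The criterion can be decided for explicit cones without continuous symmetry. The outcome is that the theorem of Chang and Spruck has a converse.

\begin{theorem}\label{quad}
Let $C\subset\R^{n+1}$ be the cone defined by a nondegenerate indefinite quadratic form. Then $C$ carries a self-shrinking end if and only if it is isoparametric, that is, if and only if the form has exactly two distinct eigenvalues.
\end{theorem}

For instance, no self-shrinker in $\R^3$ has an end asymptotic to a noncircular elliptic cone, however small its eccentricity. In $\R^3$ we can allow any degree. Write $x\cdot x=\sum x_i^2$ on $\C^3$. A \emph{null flex} of a curve in $\C\mathbb P^2$ is a branch, centered on the conic $x\cdot x=0$, which meets the tangent line of that conic with multiplicity more than twice the multiplicity of the branch. At a smooth point this is an inflection at which the curve is tangent to the conic. Irreducible curves of degree two have no null flex, and neither does a generic curve of any degree.

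\begin{theorem}\label{alg}
Let $\Gamma\subset\Sp^2$ be a smooth closed connected curve on which a homogeneous polynomial $P\ne0$ vanishes. Suppose that the complex projective curve $P=0$ has no null flex. Then the cone over $\Gamma$ carries a self-shrinking end if and only if $\Gamma$ is a circle.
\end{theorem}

We do not know whether the hypothesis on null flexes can be dropped.

The model for Theorem \ref{main} is the work of Lutz, Miyake and Sch\"afke \cite{LMS}, who characterized the Borel summable formal solutions of the heat equation. Borel transforms were applied to nonlinear evolution equations by Costin and Tanveer \cite{CT}. The point here is that the existence of a real solution forces summability. Analyticity of the link has a counterpart for Ricci solitons, due to Kotschwar and Wang \cite{KW}.

The paper is organized as follows. In Section \ref{s2} we derive the equation for $u$ and its formal solution. In Section \ref{s3} we continue an arbitrary end in the variable $z=r^2$ to the negative axis, from above and from below. This gives two complex self-expanders asymptotic to $C$, and we show that their difference has Gaussian decay. Theorem \ref{main} is proved in Section \ref{s4}. In Section \ref{s5} we propagate the holomorphy of $\hu$ into the complexification of $\Gamma$. In Section \ref{s6} we prove Theorems \ref{quad} and \ref{alg} by blowing up at a complex point where the link degenerates. Section \ref{app} contains two lemmas on Gevrey series. The letters $K$ and $c$ denote positive constants that may change from line to line.

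\section{The self-shrinker equation for a normal graph over a cone}\label{s2}

Let $M\subset\R^N$ be a submanifold with metric $g$, second fundamental form $A$ and shape operators $A_\nu$. For a small normal field $U$ put $S=I-A_U$. The graph $x+U$ has metric $\tilde g_{ij}=\langle Se_i,Se_j\rangle+\langle\nabla_iU,\nabla_jU\rangle$. It moves by mean curvature exactly when $U_t-\tilde g^{ij}\nabla_i\nabla_j(x+U)$ is tangent to it, that is, when
\begin{equation}\label{flow}
\begin{aligned}
U_t&=\tilde g^{ij}\big(\nabla_i\nabla_jU+A(Se_i,e_j)+\nabla_{T_{ij}}U\big),\\
T_{ij}&=S^{-1}\big((\nabla_iA)_Ue_j+A_{\nabla_iU}e_j+A_{\nabla_jU}e_i\big).
\end{aligned}
\end{equation}
There is a unique formal solution $\sum_{k\ge1}U_kt^k$. Each $U_k$ is a universal polynomial in $g^{-1}$, $A$ and the covariant derivatives of $A$, and
\begin{equation}\label{lin}
U_k=\frac1{k!}\Delta^{k-1}\bH+\text{terms of degree at least two in $A$}.
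\end{equation}
These formulas also make sense for a complex hypersurface of $\C^{n+1}$ on which $dx\cdot dx$ is nondegenerate. In that case we choose a local unit normal and regard $U_k$ as a function. An affine map that multiplies the metric by $\lambda^{-2}$ then multiplies $U_k$ by $\lambda^{2k-1}$, up to the choice of normal.

Now let $M=C$. The flow of \eqref{graph} is
\begin{equation}\label{Uu}
U(r\theta,t)=r\,u(-r^2/t,\theta).
\end{equation}
Put $\vt=z\partial_z$ and $D=(\vt,\nabla)$. From now on $\nabla$, $\Delta$ and $\bH$, when used with $u$, refer to $\Gamma\subset\Sp^{N-1}$. Equation \eqref{flow} becomes
\begin{equation}\label{eq}
z\vt u=\bH+4\vt^2u+2n\vt u+Ju+\mathcal N(u),
\end{equation}
where $Ju=\Delta u+(n-1)u+\sum\langle A_{ij},u\rangle A_{ij}$ is the Jacobi operator of $\Gamma$ and
\[
\mathcal N(u)=\mathcal A(\theta,u,Du)D^2u+\mathcal B(\theta,u,Du).
\]
The coefficients $\mathcal A$ and $\mathcal B$ are rational in $(u,Du)$, with denominators equal to $1$ at the origin. There $\mathcal A$ vanishes and $\mathcal B$ vanishes to second order. Since $A_U\partial_r=0$, the coefficient $4(\tilde g^{rr}-1)$ of $\vt^2u$ in $\mathcal N$ also vanishes to second order.

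The formal solution of \eqref{eq} has coefficients $a_k=(-1)^kU_k|_\Gamma$, and
\begin{equation}\label{rec}
a_1=-\bH,\qquad -(k+1)a_{k+1}=(4k^2-2nk+J)a_k+\mathcal N_k .
\end{equation}
Here $\mathcal N_k$ is the coefficient of $z^{-k}$ in $\mathcal N(\sum_{j<k}a_jz^{-j})$.

A self-shrinking end is the same thing as a solution of \eqref{eq} for large $z$ with $D^ju\to0$ uniformly as $z\to\infty$, for every $j$. It is enough to have a $C^2$ solution with this property for $j\le2$. Indeed, $U_t$ and $\nabla^2U$ are then bounded near $\Gamma$ up to $t=0$. The Schauder estimates for \eqref{flow} bound all higher derivatives, and these tend to zero by interpolation. For any end, $U$ is smooth up to $t=0$ and vanishes there, so its Taylor series in $t$ is the formal solution.

\section{Analytic continuation and a priori estimates}\label{s3}

Throughout this section $u$ is a self-shrinking end.

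\begin{lemma}\label{an}
The link $\Gamma$ is real analytic. There are $R,\phi_0>0$ and a neighborhood $\Gamma'$ of $\Gamma$ in its complexification such that $u$ extends holomorphically to $\{|z|>R,\ |\arg z|<\phi_0\}\times\Gamma'$, and $u=a_1z^{-1}+a_2z^{-2}+O(|z|^{-3})$ there.
\end{lemma}

\begin{proof}
We use Angenent's parameter trick \cite{An}, in the local form of \cite{EPS}. Near a point of $\Gamma$ the flow is the graph of a smooth solution of $f_t=g^{ij}(Df)f_{ij}$ on $\bar B\times[-\tau,0]$, where $B\subset\R^n$ is a ball. Let $\chi$ be a cutoff that vanishes near the parabolic boundary and equals $1$ on $B'\times[-\tau/2,0]$, for a smaller ball $B'$. For small $a\in\R^n$, the function $f_a(x,t)=f(x+\chi(x,t)a,t)$ solves a parabolic system whose coefficients are analytic in $(a,Df_a)$. Its initial and boundary values do not depend on $a$. The linearized problem at $a=0$ is uniquely solvable in parabolic H\"older spaces, so $a\mapsto f_a$ is analytic by the implicit function theorem.

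Hence the functions $f(\cdot,t)$, $-\tau/2\le t\le0$, extend to bounded holomorphic functions on a fixed complex ball. By the equation, so does each time derivative of $f$. In particular $C$ is analytic. By the holomorphic implicit function theorem, $U$ has the same properties on a complex neighborhood of $\Gamma$ in $C$, for $t$ close to $0$. Now apply Taylor's formula in $t$, and use \eqref{Uu} with complex $r$ near $1$.
\end{proof}

\begin{proposition}\label{rot}
After increasing $R$ and shrinking $\Gamma'$, $u$ continues holomorphically to a neighborhood of $\{|z|\ge R,\ |\arg z|\le\pi\}\times\Gamma'$, with $z$ on the Riemann surface of the logarithm. On this set $|D^ju|\le K/|z|$ for $j\le2$.
\end{proposition}

\begin{proof}
By complex conjugation it suffices to treat $\arg z\ge0$. Fix $z_0$ with $|z_0|$ large and $0<\arg z_0<\phi_0/2$. We solve \eqref{eq} along an arc $z=z_0e^{i\phi}$, $0\le\phi\le\phi_1<2\pi$, on which $\im z>-1$.

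\emph{Step 1: a damped wave equation.}
On the arc $\vt=-i\partial_\phi$. Put $v=u-a_1z^{-1}-a_2z^{-2}$. The leading terms of \eqref{eq} are $4v_{\phi\phi}=izv_\phi+\Delta v$. Solving the full equation for $v_{\phi\phi}$ and setting $Y=(v,\nabla v,2v_\phi)$, we obtain
\begin{equation}\label{sys}
Y_\phi=\mathcal PY+\tfrac{iz}4\pi_3Y+G,\qquad G=G_0(z)+G_1(z,Y)Y+G_2(z,Y)\nabla Y .
\end{equation}
Here $\pi_3$ is the projection onto the last component. The operator $\mathcal P$ is of first order, with analytic coefficients independent of $z$. Its principal part is $(0,\frac12\nabla Y_3,\frac12\operatorname{div}Y_2)$, which is skew-adjoint. The $G_i$ are holomorphic, and for $\theta\in\Gamma'$ and $|Y|\le1/|z|$,
\begin{equation}\label{G}
G_0=O(|z|^{-2}),\qquad G_1,G_2=O(|z|^{-1}).
\end{equation}
The estimate for $G_1$ uses the fact that the coefficient of $\vt^2u$ is $4+O(|z|^{-2})$. The system preserves the relation $Y_2=\nabla Y_1$. By Lemma \ref{an}, the initial value $Y(0)$ is $O(|z_0|^{-3})$.

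\emph{Step 2: the linear estimate.}
The coefficients of $G$ are complex, so the nonlinear system need not be hyperbolic. We therefore use analytic norms, in the manner of Nelson \cite{N}. Let $V_1,\dots,V_N$ be the tangential projections to $\Gamma$ of the coordinate vector fields. For a word $I=(i_1,\dots,i_k)$ let $\nabla^I=\nabla_{V_{i_1}}\cdots\nabla_{V_{i_k}}$. Put
\[
y_k=\max_{|I|=k}\|\nabla^IY\|_{H^n(\Gamma)},\qquad
\|Y\|_\delta=\sum_{k\ge0}\frac{\delta^k}{k!}y_k,\qquad
\|Y\|'_\delta=\sum_{k\ge0}\frac{\delta^k}{k!}y_{k+1}.
\]
By Leibniz's rule, $\|\cdot\|_\delta$ is submultiplicative up to a constant, and $\|\nabla Y\|_\delta\le K(\|Y\|_\delta+\|Y\|_\delta')$. For small $\delta$, the norm $\|Y\|_\delta$ is bounded by a multiple of $\sup_{\Gamma'}|Y|$. Conversely, it controls the holomorphic extension of $Y$ to a neighborhood of $\Gamma$ depending only on $\delta$.

Consider the linear symmetric hyperbolic system obtained from \eqref{sys} by replacing $G$ with a given smooth $f$. It has a unique smooth solution. The projection $\pi_3$ commutes with $\nabla^I$, and $\re(iz)\le1$, so the large term has a favorable sign in the energy estimate. A $j$-fold commutator of the $\nabla_{V_i}$ with $\mathcal P$ is a first order operator. By Cauchy's estimates its norm from $H^{n+1}$ to $H^n$ is at most $K^{j+1}j!$. Thus
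\[
\frac{dy_k}{d\phi}\le Ky_k+\sum_{j=1}^k\binom kjK^{j+1}j!\,(y_{k-j}+y_{k-j+1})+\max_{|I|=k}\|\nabla^If\|_{H^n}.
\]
Let $\delta=\delta_0e^{-\Lambda\phi}$ with $\delta_0$ small. Multiply by $\delta^k/k!$ and sum over $k\le m$. The commutator terms contribute at most $K\delta\sum_{l<m}\delta^l(y_l+y_{l+1})/l!$. Differentiating $\delta$ contributes $-\Lambda\delta\sum_{l<m}\delta^ly_{l+1}/l!$. Fix $\Lambda$ large, apply Gronwall's inequality and let $m\to\infty$. We obtain
\begin{equation}\label{en}
[Y]:=\sup_\phi\|Y\|_{\delta(\phi)}+\int_0^{\phi_1}\|Y\|'_{\delta(\phi)}\,d\phi
\le K\Big(\|Y(0)\|_{\delta_0}+\int_0^{\phi_1}\|f\|_{\delta(\phi)}\,d\phi\Big).
\end{equation}
The constant is independent of $z_0$, and is uniform when $\delta_0$ stays away from $0$.

\emph{Step 3: the nonlinear problem.}
Expand $G_1$ and $G_2$ in powers of $Y$ and use \eqref{G}. On the ball $[Y]\le c/|z_0|$ this gives
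\[
\int_0^{\phi_1}\|G(Y)-G(\tilde Y)\|_{\delta(\phi)}\,d\phi\le\frac K{|z_0|}[Y-\tilde Y].
\]
By \eqref{en} and the contraction principle, for large $|z_0|$ the system \eqref{sys} has a unique solution $Y(\phi;z_0)$ in this ball, and $[Y]\le K|z_0|^{-2}$. As a limit of the iteration, it is holomorphic in $z_0$. By uniqueness it agrees with the given end in the sector of Lemma \ref{an}. Uniqueness with a smaller $\delta_0$ then gives $Y(\phi+h;z_0)=Y(\phi;z_0e^{ih})$ for small $h>0$. So $Y$ is a holomorphic function of $z=z_0e^{i\phi}$. Finally, $v$, $Dv$ and $\nabla Dv$ are $O(|z|^{-2})$, and \eqref{sys} gives $\vt^2v=O(|z|^{-1})$.
\end{proof}

On the negative axis, \eqref{eq} is the equation of a self-expander. For real self-expanders asymptotic to the same cone, Gaussian decay of the difference is known; see \cite{B}. We need the following version for complex solutions.

\begin{proposition}\label{jump}
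Let $w(x,\theta)=u(xe^{i\pi},\theta)-u(xe^{-i\pi},\theta)$ for $x\ge R$. For each $\beta\in(0,\frac14)$ there is a complex neighborhood $\Gamma_\beta$ of $\Gamma$ on which $|w|\le K_\beta e^{-\beta x}$.
\end{proposition}

\begin{proof}
Subtracting the two equations and using Proposition \ref{rot}, we have on $\Gamma$
\[
4\vt^2w+x\vt w+\Delta w=\mathcal E\,D^2w+O(|w|+|Dw|),\qquad |\mathcal E|+|D\mathcal E|=O(1/x),
\]
where now $\vt=x\partial_x$. Let $\chi=\beta\min(x,x_1)$, $p=\vt\chi$ and $f=e^\chi w$. Multiply by $e^{2\chi}\bar w$, take real parts, and integrate by parts over $[R_\beta,\infty)\times\Gamma$ with respect to $x^{-1}dx\,d\theta$. The boundary terms at infinity vanish because $w$ and $Dw$ are $O(1/x)$. We get
\begin{multline*}
\int4|\vt f|^2+|\nabla f|^2+\Big(\frac x2+xp-4p^2\Big)|f|^2\\
\le K_\beta+K\int\frac1x\big(|Df|+p|f|\big)^2+|f|\big(|f|+|Df|+p|f|\big),
\end{multline*}
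with $K_\beta$ independent of $x_1$. Since $p$ is $\beta x$ or $0$, we have $xp-4p^2\ge(\beta^{-1}-4)p^2$. For $R_\beta$ large, the last integral is therefore absorbed on the left. Letting $x_1\to\infty$, we see that $e^{\beta x}w$ lies in $H^1$ of the half-cylinder. Hence $\|w(x,\cdot)\|_{L^2(\Gamma)}\le K_\beta e^{-\beta x}$.

On the other hand, $w$ is holomorphic and bounded on $\Gamma'$. Sobolev interpolation gives the same decay in $C^0(\Gamma)$ with an arbitrarily small loss in $\beta$. The two constants theorem extends it to a complex neighborhood of $\Gamma$, again with an arbitrarily small loss.
\end{proof}

\section{Existence and uniqueness}\label{s4}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i), and define
\begin{equation}\label{hankel}
h(\zeta,\theta)=\frac1{2\pi i}\int_{|z|=R,\ |\arg z|<\pi}e^{z\zeta}u(z,\theta)\,dz-\frac1{2\pi i}\int_R^\infty e^{-x\zeta}w(x,\theta)\,dx .
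\end{equation}
This is $\frac1{2\pi i}\int e^{z\zeta}u\,dz$ over a Hankel contour around the negative axis. By Proposition \ref{jump}, for each $\beta<\frac14$ the function $h$ is holomorphic and bounded by $Ke^{R|\zeta|}$ on the product of $\{\re\zeta>-\beta\}$ with a complex neighborhood of $\Gamma$. For $z'>R$, Fubini's theorem and Cauchy's formula give
\[
\int_0^\infty e^{-z'\zeta}h(\zeta)\,d\zeta=\frac1{2\pi i}\int\frac{u(z)}{z'-z}\,dz=u(z'),
\]
since $u=O(1/|z|)$ outside the contour. By Watson's lemma, the derivatives of $h$ at $0$ are the coefficients of the asymptotic expansion of $u$, namely the $a_k$. Thus
\begin{equation}\label{nbhd}
\hu=h\ \text{ is holomorphic on }\{\re\zeta>-\beta\}\times\Gamma_\beta\quad\text{for every }\beta<\tfrac14 .
\end{equation}
Together with Lemma \ref{an}, this proves (ii), formula \eqref{laplace}, and the statements on analyticity.

Let $b_k$ be the sum in (iii). As formal series,
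\begin{equation}\label{euler}
\sum_{k\ge0}b_k\xi^k=\frac1{1-\xi}\,\hu\Big(\frac\xi{4(1-\xi)}\Big).
\end{equation}
The map $\zeta=\xi/(4-4\xi)$ takes the unit disk onto $\re\zeta>-\frac18$. Under (i), the right side of \eqref{euler} is therefore at most $Ke^{K/(1-|\xi|)}$ in $C^2(\Gamma)$. Cauchy's estimate on $|\xi|=1-k^{-1/2}$ gives (iii). Conversely, (iii) implies that \eqref{euler} converges in the unit disk and is at most $Ke^{K/(1-\xi)}=Ke^{K(1+4\zeta)}$ for $0\le\xi<1$. This is (ii).

Now assume (ii), and define $u$ by \eqref{laplace}. Then $\partial_z^ju$ is the Laplace transform of $(-\zeta)^j\hu$. By Watson's lemma, $u\sim\sum a_kz^{-k}$ in $C^2(\Gamma)$, and the expansion may be differentiated in $z$. In particular $D^ju\to0$ for $j\le2$.

To verify \eqref{eq}, fix $\theta$. The Laplace transforms of analytic functions on $[0,\infty)$ of exponential growth form an algebra, because that class of functions is closed under convolution. This algebra contains $1/z$ and the components of $\partial_z^j\nabla^lu(\cdot,\theta)$ for $l\le2$. Take the difference of the two sides of \eqref{eq}, clear denominators, and divide by a high power of $z$. The result lies in the algebra, and its asymptotic expansion is zero. So it is the Laplace transform of an analytic function whose Taylor series at $0$ vanishes, and hence it is zero. This proves (i).

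It remains to show that $\frac14$ is optimal. Let $\Gamma\subset\Sp^2$ be a circle of geodesic curvature $\kappa$. Its cone carries an end, by \cite{KM} or Proposition \ref{iso} below. By scaling, each term of $U_k$ has at most $2k-1$ factors, so $a_k$ is a polynomial in $\kappa$ of degree less than $2k$. Differentiating \eqref{rec} at $\kappa=0$ gives
\[
-(k+1)a_{k+1}'(0)=(2k-1)^2a_k'(0),\qquad\text{so}\qquad(|a_k'(0)|/k!)^{1/k}\to4 .
\]
Suppose that for some $\rho>\frac14$ the sequence $\rho^ka_k(\kappa)/k!$ were bounded for each $\kappa\in[-1,1]$. Leja's lemma \cite{L} states that polynomials $p_k$ of degree $O(k)$, bounded at each point of an interval, satisfy $|p_k|\le K_\e(1+\e)^k$ on a complex neighborhood of the interval depending on $\e$. Cauchy's estimate for $a_k'(0)$ would then give $4\rho\le1$, a contradiction.
\end{proof}

For isoparametric hypersurfaces the next statement is due to Chang and Spruck \cite{CS}. We include a short proof by a fixed point argument of the kind used in \cite{KM}.

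\begin{proposition}\label{iso}
If $\Gamma$ is an isoparametric hypersurface, or an orbit of a closed subgroup of $O(N)$, then $C$ carries a self-shrinking end.
\end{proposition}

\begin{proof}
Let $E$ be the finite dimensional space of constant multiples of the unit normal in the first case, and of invariant normal fields in the second. For $u$ with values in $E$, equation \eqref{eq} is a system of ordinary differential equations
\[
4\alpha\,\vt^2u=z\vt u-h(u,\vt u),\qquad \alpha=\tilde g^{rr}=1+O(|u|^2+|\vt u|^2),\quad h(0,0)=\bH .
\]
Put $p=\vt u$ and $\tilde h=(h+(\alpha-1)zp)/\alpha$, so that $4zp_z=zp-\tilde h$. It suffices to solve
\[
p(z)=\int_z^\infty e^{(z-y)/4}\,\frac{\tilde h(y)}{4y}\,dy,\qquad u(z)=-\int_z^\infty\frac{p(y)}y\,dy .
\]
On the ball $\sup_{z\ge R}z|p|\le|\bH|+1$ we have $\tilde h=\bH+O(1/z)$, and the map $p\mapsto\tilde h$ into $L^\infty$ has Lipschitz constant $O(1/R)$. For large $R$ the contraction principle gives a solution. It satisfies $zp\to\bH$, so $u$, $\vt u$ and $\vt^2u=(zp-\tilde h)/4$ tend to $0$.
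\end{proof}

\section{Further regularity of the Borel transform}\label{s5}

From now on $N=n+1$. Let $W$ be a complex manifold of dimension $n-1$, immersed in $\{x\cdot x=1\}\subset\C^{n+1}$, on which $g=dx\cdot dx$ is nondegenerate. We also write $g$ for the dual bilinear form on covectors. The coefficients $a_k$ are defined and holomorphic on $W$. By Lemma \ref{gev} of the Appendix, $\hu$ converges near $\{0\}\times W$.

Let $\Omega$ be the set of $(\zeta,\theta)\in\C\times W$ such that $\hu$ continues holomorphically to a neighborhood of $[0,\zeta]\times\{\theta\}$. This set is open and star-shaped in $\zeta$. Functions holomorphic on $\Omega$ can be convolved, by $f*f'(\zeta)=\int_0^\zeta f(\zeta-\eta)f'(\eta)\,d\eta$.

The Borel transformation $z^{-k-1}\mapsto\zeta^k/k!$ turns products into convolutions. It turns $\vt u$ into $-\partial_\zeta(\zeta\hu)$, and $z\vt u-\bH$ into $-\partial_\zeta^2(\zeta\hu)$. After clearing denominators in \eqref{eq}, we therefore have on $\Omega$, locally in $\theta$,
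\begin{equation}\label{conv}
\zeta(1+4\zeta)\hu_{\zeta\zeta}+\Delta\hu+L_0\hu=\sum L_1\hu*\cdots*L_l\hu .
\end{equation}
The sum is finite, and each term has $l\ge2$ factors. The $L_i$ are differential operators whose coefficients are polynomial in $\zeta$ and holomorphic in $\theta$. Their order is at most two, and that of $L_0$ is at most one.

The next lemma is a version for \eqref{conv} of Zerner's theorem \cite{Z} on linear equations, and follows his argument. We write $\partial$ for the $(1,0)$ differential.

\begin{lemma}\label{zer}
Let $\zeta_0\ne0$, and let $\Phi$ be a real $C^2$ function near $(\zeta_0,\theta_0)$ that vanishes at this point. Suppose that $\{\Phi<0\}\subset\Omega$, and that at $(\zeta_0,\theta_0)$
\[
\re(\zeta\partial_\zeta\Phi)>0,\qquad \zeta(1+4\zeta)(\partial_\zeta\Phi)^2+g(\partial_\theta\Phi,\partial_\theta\Phi)\ne0 .
\]
Then $(\zeta_0,\theta_0)\in\Omega$.
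\end{lemma}

\begin{proof}
Take coordinates with $\theta_0=0$. Let $\zeta=h_0(\theta)$ be the complex tangent hyperplane of $\{\Phi=0\}$, and put $h=(1-\e)h_0$. Then $\Phi(h(\theta),\theta)\le-c\e+K|\theta|^2$. Hence $[0,h(\theta)]\times\{\theta\}\subset\Omega$ for $|\theta|<c\sqrt\e$. For $f$ holomorphic on $\Omega$, put $f^\sharp(y,\theta)=f(h(\theta)+y,\theta)$.

We claim that for $f_1,\dots,f_l$ holomorphic on $\Omega$ and small $y$,
\begin{equation}\label{volt}
(f_1*\cdots*f_l)^\sharp(y,\theta)=\sum_i\int_0^yk_i(y-y',\theta)f_i^\sharp(y',\theta)\,dy'+r(y,\theta).
\end{equation}
Here $k_i$ is the convolution of the factors other than $f_i$. The remainder $r$ is holomorphic for $|y|<c$ and $|\theta|<c\sqrt\e$, with $c$ independent of $\e$. For $l=2$ and $\zeta=h+y$, write
\[
f_1*f_2(\zeta)=\int_{\zeta/2}^\zeta\big(f_1(\zeta-\eta)f_2(\eta)+f_2(\zeta-\eta)f_1(\eta)\big)\,d\eta
\]
and integrate along the polygon with vertices $\zeta/2$, $h/2$, $h$, $\zeta$. The last side gives the sum in \eqref{volt}. On the first two sides, $\zeta-\eta$ lies within $|y|$ of $[0,h/2]$, and $\eta$ lies either within $|y|$ of $h/2$ or on $[0,h]$. A fixed neighborhood of $[0,\zeta_0/2]\times\{0\}$ is contained in $\Omega$, so these sides give an admissible $r$. The general case follows by induction on $l$.

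The hyperplanes $y=0$ are uniformly noncharacteristic for small $\e$. By \eqref{volt}, $v=\hu^\sharp$ therefore solves a \emph{linear} equation
\[
v_{yy}=\sum_{\substack{j+|\alpha|\le2\\ j\le1}}c_{j\alpha}\,\partial_y^j\partial_\theta^\alpha v+\sum_{j+|\alpha|\le2}\int_0^yk_{j\alpha}(y,y',\theta)\,\partial_y^j\partial_\theta^\alpha v(y',\theta)\,dy'+r .
\]
The $c_{j\alpha}$ and $k_{j\alpha}$ are holomorphic and bounded on a fixed polydisk, uniformly in $\e$. The function $r$ and the Cauchy data of $v$ on $y=0$ are holomorphic on a polydisk of radius $c\sqrt\e$. Rescale this polydisk to unit size; the coefficients remain bounded.

If $\bar k$ and $\bar f$ are majorant series for $k$ and $f$, then $y\,\bar k(y,y,\theta)\bar f(y,\theta)$ majorizes $\int_0^ykf\,dy'$. So $v$ is majorized by the solution of a linear differential equation. That equation can be solved for the second $y$-derivative, since this occurs on the right only with a factor $y$. By the Cauchy--Kovalevskaya theorem and linearity, the majorant converges on a polydisk depending only on the bounds for the coefficients. Thus $v$ is holomorphic for $|y|,|\theta|<c'\sqrt\e$, with $c'$ independent of $\e$. For small $\e$ this polydisk contains $(y,\theta)=(\e\zeta_0,0)$, which is the point $(\zeta_0,\theta_0)$.
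\end{proof}

Let $\Pi=\{\re\zeta>-\frac18\}$ and $\mathcal Z=(\Pi\times W)\setminus\Omega$. Let $F$ be the closure of the projection of $\mathcal Z$ to $W$. If $W$ is a complexification of $\Gamma$ and $C$ carries an end, then \eqref{nbhd} gives
\begin{equation}\label{disj}
F\cap\Gamma=\emptyset .
\end{equation}
The set $F$ satisfies a maximum principle.

\begin{proposition}\label{max}
Let $\varphi$ be a real $C^2$ function near $\theta_0\in F$. If $\varphi|_F$ has a local minimum at $\theta_0$, then $g(\partial\varphi,\partial\varphi)\in[0,\infty)$ at $\theta_0$.
\end{proposition}

\begin{proof}
We may assume that $\varphi(\theta_0)=0$ and $\varphi\ge|\theta-\theta_0|^2$ on $F\cap B$, where $B$ is a closed coordinate ball about $\theta_0$. Put $\zeta=\frac14\sinh^2\sigma$ with $\sigma=a+ib$. The strip $|b|<\pi/4$, modulo $\sigma\mapsto-\sigma$, corresponds to $\Pi$, and
\[
\zeta(1+4\zeta)(\partial_\zeta f)^2=(\partial_\sigma f)^2,\qquad
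\zeta\frac{d\sigma}{d\zeta}=\frac12\tanh\sigma=\frac{\sinh2a+i\sin2b}{2(\cosh2a+\cos2b)} .
\]
Hence $\psi=\e(a^2+\tan^22b)$ is a proper function on $\Pi$. Away from $\zeta=0$ it is smooth and has positive radial derivative.

Let $(\zeta_\e,\theta_\e)$ minimize $\psi+\varphi$ on $\mathcal Z\cap(\Pi\times B)$, and let $m_\e$ be the minimum. Then $\zeta_\e\ne0$. Since $\theta_0\in F$, we have $m_\e\to0$ as $\e\to0$. It follows that $\theta_\e\to\theta_0$, and that $\re\partial_\sigma\psi=\e a\to0$ at $\zeta_\e$. Lemma \ref{zer}, applied to $\Phi=\psi+\varphi-m_\e$, forces
\[
g(\partial\varphi,\partial\varphi)(\theta_\e)=-(\partial_\sigma\psi)^2(\zeta_\e).
\]
In particular $\partial_\sigma\psi(\zeta_\e)$ is bounded, and its limit points are purely imaginary. The proposition follows.
\end{proof}

Call a formal series $\sum c_kt^k$ \emph{tame} if $(|c_k|/k!)^{1/k}\to0$. The last lemma of this section says that blow-ups along a curve outside $F$ are tame.

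\begin{lemma}\label{blow}
Let $\theta(s)$, $0<s<s_0$, be a curve in $W\setminus F$, and let $\lambda(s)=O(s)$. Suppose that the functions $A_k(s)=\lambda(s)^{2k-1}a_k(\theta(s))$ extend holomorphically to $|s|<s_0$, with $|A_k|\le K^kk!$. Then $\sum_kA_k^{(m)}(0)t^k$ is tame for every $m\ge0$.
\end{lemma}

\begin{proof}
On a compact subset of $W\setminus F$ we have $|a_k|\le K'9^kk!$, by Cauchy's estimate in $|\zeta|<\frac18$. Hence $|A_k|\le K_\e(K\e^2)^kk!$ on $[\e/2,\e]$. In the slit disk $\{|s|<\e\}\setminus[\e/2,\e]$, the slit has harmonic measure at least $\omega>0$ at all points of $|s|\le\e/4$, with $\omega$ independent of $\e$. The two constants theorem gives $|A_k|\le K_\e(K\e^{2\omega})^kk!$ for $|s|\le\e/4$. Apply Cauchy's estimate, and let $k\to\infty$ and then $\e\to0$.
\end{proof}

\section{Quadratic and algebraic cones}\label{s6}

We first study the model that arises at a point with isotropic tangent space.

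\begin{lemma}\label{model}
Give $\C^{n+1}$ the metric $dX\,dY+dZ\cdot dZ$, where $Z\in\C^{n-1}$. Let $q>1$ and $\mu\in\C\setminus\{0\}$. At any point with $X\ne0$ of the hypersurface $Y=\mu X^q$, the formal solution $\sum U_kt^k$ of \eqref{flow} is not tame.
\end{lemma}

\begin{proof}
After a similarity, the hypersurface is $Y=X^q/q$ and the point has $X=1$. The variable $Z$ plays no role. The normal direction is $(1,-X^{q-1})$. By the scaling symmetry $(X,Y,t)\mapsto(\lambda X,\lambda^qY,\lambda^{q+1}t)$, the formal flow is
\[
X=\xi(1+V(\tau)),\qquad Y=\xi^q\big(q^{-1}-V(\tau)\big),\qquad\tau=t\xi^{-q-1},
\]
where $V$ is a constant multiple of $\sum U_k\tau^k$.

Suppose that $V$ is tame. Put $T=tX^{-q-1}=\tau(1+V)^{-q-1}$. By Lemma \ref{tame} of the Appendix, $Y=X^qf(T)$ with $f$ tame. By the same lemma,
\[
p:=1/Y_X=X^{1-q}\sum_{k\ge0}c_kT^k,\qquad c_0=1,
\]
where the series is tame.

The graph $Y(X,t)$ has metric $Y_X\,dX^2$, so the flow equation is $Y_t=Y_{XX}/Y_X$. Therefore $p_t=pp_{XX}-p_X^2$. Comparing coefficients and symmetrizing,
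\[
2(k+1)c_{k+1}=\sum_{i+j=k}\big((q+1)^2(i-j)^2+(q+1)k+2(q-1)\big)c_ic_j .
\]
Thus $c_1=q-1$ and all $c_k$ are positive. Keeping only the terms with $i=0$ or $j=0$ gives $c_{k+1}\ge kc_k$. Hence $c_k\ge(q-1)(k-1)!$, which contradicts tameness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
Write the form as $P(x)=\sum c_ix_i^2$. If it has two distinct eigenvalues, the link is a product of spheres and Proposition \ref{iso} applies. Suppose that it has at least three, and that $C$ carries an end. Changing the sign and reordering, we may assume $c_1>c_2>0>c_3$, where $c_2$ is the smallest positive and $c_3$ the largest negative eigenvalue. Put
\[
Q=\sum c_i^2x_i^2,\qquad W=\{x\in\C^{n+1}:x\cdot x=1,\ P=0,\ Q\ne0\}.
\]
The normal space of $W$ is spanned by the orthogonal vectors $x$ and $(c_ix_i)$, whose squares are $1$ and $Q$. So $g$ is nondegenerate on $W$.

\emph{Step 1: a Lorentzian slice.}
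Put $\xi=(-ix_1,x_2,\dots,x_{n+1})$ and $y=\re\xi_1$. Let $M$ be the set of points of $\{x\cdot x=1,\ P=0\}$ at which $\xi$ is real. On $M$,
\[
Q=-c_2c_3+\sum_i(c_i-c_2)(c_i-c_3)x_i^2\ge(c_1-c_2)(c_1-c_3)(y_0^2-y^2),
\]
where $y_0^2=|c_2c_3|/((c_1-c_2)(c_1-c_3))$. So $M\cap\{|y|<y_0\}$ is the real locus of an open subset of $W$. It lies in Minkowski space and has spacelike normal space. Hence it is Lorentzian, and $dy$ is timelike on it. Also $M\cap\{y=0\}\subset\Gamma$.

\emph{Step 2: the set $M\cap\{0\le y<y_0\}$ misses $F$.}
Suppose it contains a point of $F$, and choose $y_1<y_0$ larger than the value of $y$ at this point. Put
\[
d=|\im\xi|,\qquad\varphi=y+\Lambda e^{my}d^2 ,
\]
where $m$ and $\Lambda$ are large. The points of $\{x\cdot x=1,\ P=0\}$ with $y\ge0$ and $\varphi\le y_1$ form a compact set. As $\Lambda\to\infty$, this set shrinks to $M\cap\{0\le y\le y_1\}$. For large $\Lambda$ it therefore lies in $W$, and by \eqref{disj} its face $y=0$ misses $F$. Consequently $\varphi|_F$ has a local minimum at a point $\xi$ of this set. There
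\[
2\partial\varphi=\eta:=\lambda\,d\xi_1-i\omega,\qquad\omega=2\Lambda e^{my}\sum_j(\im\xi_j)\,d\xi_j,\qquad\lambda=1+\tfrac m2\,d\,|\omega| .
\]

We can write $\xi=\xi^0+iv+O(d^2)$ with $\xi^0\in M$ and $v\in T_{\xi^0}M$. So the restriction of the real covector $\omega$ to $T_{\xi^0}M$ has Euclidean norm at least $|\omega|/2$. Decompose this restriction as $\mu\,dy+\omega'$ with $g(\omega',dy)=0$. Then $\omega'$ is spacelike or zero. Write $g(dy,dy)=-\alpha^2$ with $\alpha>0$. For $\tau\ge0$ put $\rho=(g(\omega',\omega')+\tau)^{1/2}$. Then
\[
|g_{\xi^0}(\eta,\eta)-\tau|=|\alpha\lambda-i(\alpha\mu+\rho)|\,|\alpha\lambda-i(\alpha\mu-\rho)|\ge c\lambda(\lambda+|\omega|).
\]
On the other hand,
\[
|g_\xi(\eta,\eta)-g_{\xi^0}(\eta,\eta)|\le Kd(\lambda+|\omega|)^2\le K(d+2/m)\,\lambda(\lambda+|\omega|).
\]
The constants do not depend on $m$ or $\Lambda$, and $d^2\le y_1/\Lambda$. For large $m$ and $\Lambda$ we conclude that $g_\xi(\eta,\eta)\notin[0,\infty)$. This contradicts Proposition \ref{max}.

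\emph{Step 3: the blow-up.}
Define a holomorphic curve $\theta(s)$, for small $s$, by $x_i=0$ for $i>3$ and
\[
x_i^2=\frac{s^2+c_jc_l}{(c_i-c_j)(c_i-c_l)},\qquad\{i,j,l\}=\{1,2,3\}.
\]
It lies on the complex link and has $Q=s^2$. At $s=0$ we have $x_1^2=-y_0^2$ and $x_2^2,x_3^2>0$. Choose the branch with $y(0)=y_0$. For small $s>0$, the point $\theta(s)$ lies in $M\cap\{0<y<y_0\}$, and hence in $W\setminus F$.

Let $p=\theta(0)$ and $\nu=(c_ip_i)$. Direct computation gives
\[
\nu\cdot\nu=0,\qquad P(\nu)=c_1c_2c_3\ne0,\qquad\theta(s)=p+\frac{s^2}{2c_1c_2c_3}\,\nu+O(s^4).
\]
Choose a null vector $\nu^*$ with $\nu\cdot\nu^*=\frac12$, and write $x=p+X\nu+Y\nu^*+Z$ with $Z\perp\nu,\nu^*$. The metric is $dX\,dY+dZ\cdot dZ$, and the map $S_s(X,Y,Z)=(s^2X,s^4Y,s^3Z)$ multiplies it by $s^6$. Since $P(x)=Y+P(x-p)$,
\[
s^{-4}P\circ S_s=Y+c_1c_2c_3X^2+O(s),
\]
and the left side is a polynomial in $s$. Also $S_s^{-1}\theta(s)$ is holomorphic at $s=0$, with $X\ne0$ there.

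So the germs of $S_s^{-1}\{P=0\}$ at $S_s^{-1}\theta(s)$ form a holomorphic family of nondegenerate hypersurfaces, including $s=0$. By Lemma \ref{gev}, the hypotheses of Lemma \ref{blow} hold with $\lambda=s^3$. Up to sign, the $A_k(0)$ are the coefficients $U_k$ of $Y=-c_1c_2c_3X^2$. Lemma \ref{blow} says that they form a tame series, contradicting Lemma \ref{model}.

Thus a form with three or more distinct eigenvalues defines a cone with no end. By Proposition \ref{iso}, such a cone is not isoparametric.
\end{proof}

When the link has two components, the antipodal map exchanges them. So the theorem also applies to each nappe separately.

\begin{proof}[Proof of Theorem \ref{alg}]
Circles are covered by Proposition \ref{iso}. Suppose that $C$ carries an end. Let $\gamma(\ell)$ be the arclength parametrization of $\Gamma$. With $\nu=\gamma\times\gamma'$, the Frenet equations are
\begin{equation}\label{fren}
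\gamma''+\gamma=\kappa\nu,\qquad\nu'=-\kappa\gamma' .
\end{equation}
Let $|\im\ell|<L$ be the largest strip to which $\gamma$ extends holomorphically. Let $W$ be its quotient by the period, so that $g=d\ell^2$.

In this situation $F$ is empty. Otherwise, by \eqref{disj}, $\varphi=|\im\ell|$ would attain a positive minimum on $F$. This is impossible by Proposition \ref{max}, since $g(\partial\varphi,\partial\varphi)=-\frac14$.

\emph{Step 1: completeness.}
Let $\mathcal X$ be the compact Riemann surface of the component of the curve $\{P=0,\ x\cdot x=1\}$ that contains $\Gamma$. Then $\gamma$ lifts to a map $W\to\mathcal X$. Let $\mathcal X_0$ be the complement in $\mathcal X$ of the poles of $x$. We claim that $\mathcal X_0$ is complete for the singular flat metric $|dx\cdot dx|^{1/2}$.

A pole of $x$ projects to a point of the null conic. Choose linear coordinates in which $x\cdot x=YZ-X^2$ and this point is $[0:0:1]$. The tangent line of the conic is $Y=0$. In the chart $Z=1$, the metric of the complex sphere is
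\[
-\frac{dX^2}E-\frac{dE^2}{4E^2},\qquad E=Y-X^2 .
\]
If $E$ and $X^2$ vanish to different orders along the branch, this has a pole of order at least two. If $E\sim\mu X^2$, its leading term is $-(1+\mu^{-1})\,dX^2/X^2$, which has a double pole unless $\mu=-1$. But $\mu=-1$ means $Y=o(X^2)$, which is a null flex. This proves the claim.

\emph{Step 2: $L=\infty$.}
Suppose $L<\infty$. There is a point $\ell_0$ with $\im\ell_0=L$ to which $\gamma$ does not continue. The vertical segment below $\ell_0$ has finite length, so its image converges to a point $p\in\mathcal X_0$. On a branched cover of a neighborhood of $p$, choose a parameter $s$ such that $\ell-\ell_0=-is^e$ for a positive integer $e$, with the segment given by $s>0$. The corresponding point $\theta(s)$ of the complex sphere is holomorphic at $s=0$.

Choose linear coordinates with $x\cdot x=XY+Z^2$ and $\theta(0)=(0,0,1)$. Neither $X$ nor $Y$ vanishes identically on the curve, since $g\ne0$. Passing to a double cover if necessary, let their orders in $s$ be $2a\le2b$. Then $Z=1+O(s^{2a+2b})$.

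First suppose $a<b$. Put $\lambda=s^{a+b}$ and $S_s(X,Y,Z)=(s^{2a}X,s^{2b}Y,\lambda Z)$. The rescaled cone is parametrized near $(\xi,\rho)=(1,0)$ by
\[
S_s^{-1}\big((1+\lambda\rho)\,\theta(\xi s)-\theta(0)\big).
\]
This is holomorphic at $s=0$, where it equals $(\mu_1\xi^{2a},\mu_2\xi^{2b},\rho)$ with $\mu_1\mu_2\ne0$. As in the previous proof, Lemmas \ref{gev} and \ref{blow} contradict Lemma \ref{model}, now with $q=b/a$.

Next suppose $a=b$. Then $e=2a$, so $\gamma'$ and $\nu$ are holomorphic in $s$ at $0$. Put $\lambda=\ell-\ell_0$. The function $\lambda\kappa=e^{-1}s\,\partial_s\gamma'\cdot\nu$ is holomorphic in $s$ and vanishes at $0$. So $\kappa$ is a convergent Puiseux series in $\lambda$ with exponents greater than $-1$. These are not all integers, since otherwise \eqref{fren} would continue $\gamma$ to $\ell_0$. Let $\mu\lambda^\alpha$ be the first nonzero term with nonintegral exponent.

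Use the coordinates $r=1+\lambda\rho$ and $\ell=\ell_0+\lambda\xi$, and rescale the cone by $\lambda^{-1}$. Its fundamental forms become
\[
d\rho^2+(1+\lambda\rho)^2d\xi^2,\qquad(1+\lambda\rho)\,\lambda\kappa(\ell_0+\lambda\xi)\,d\xi^2 .
\]
They are holomorphic near $(\xi,\rho,s)=(1,0,0)$, and at $s=0$ they are the forms of a plane. By Lemma \ref{gev}, the hypotheses of Lemma \ref{blow} hold. The first nonintegral power of $\lambda$ in these forms is $\lambda^{\alpha+1}$. Its coefficient in $A_k$ therefore comes only from the linear term in \eqref{lin}, and equals
\[
\pm\frac\mu{k!}\,\alpha(\alpha-1)\cdots(\alpha-2k+3).
\]
Since $\alpha$ is not an integer, these numbers do not form a tame series. This contradicts Lemma \ref{blow} with $m=e(\alpha+1)$.

\emph{Step 3: $\Gamma$ is a circle.}
Now $W$ is a complete flat cylinder. The map $\gamma$ is a local isometry from $W$ to the complement $\mathcal X^*$ of the zeros of $dx\cdot dx$ in $\mathcal X_0$, and hence a covering. Thus $\mathcal X^*$ is a complete, noncompact, oriented flat surface that is not simply connected. So it is a cylinder and the covering is finite. It follows that $\gamma$ has at most poles at the two ends of $W$. Hence $\gamma$, $\nu$ and $\kappa$ are trigonometric polynomials.

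We finish with a degree count familiar from the theory of curves of finite type. If $\kappa\not\equiv0$, then \eqref{fren} gives $\deg\kappa+\deg\nu\le\deg\gamma$ and $\deg\kappa+\deg\gamma\le\deg\nu$. So $\kappa$ is constant.
\end{proof}

\section{Appendix: Gevrey series}\label{app}

The two lemmas below are of a classical kind. We prove them in the form used above.

\begin{lemma}\label{gev}
Let $\Phi(x,j)$ be holomorphic near $(0,0)$. The formal solution $\sum_{k\ge1}U_k(x)t^k$ of $U_t=\Phi(x,U,\partial U,\partial^2U)$ satisfies $|U_k|\le K^kk!$ on a fixed neighborhood of $x=0$. The same is true, locally uniformly, if $\Phi$ depends holomorphically on parameters.
\end{lemma}

\begin{proof}
Parameters may be included among the variables $x$. Work on a small polydisk, and let $d(x)\le1$ be the distance to its boundary in the maximum norm. Nagumo's form of Cauchy's estimate says that $|f|\le d^{-p}$ implies $|\partial_if|\le e(p+1)d^{-p-1}$. Choose $K$ so that the sum of the absolute values of the Taylor coefficients of $\Phi$ of degree $l$ in $j$ is at most $K^{l+1}$. Let $m(t)=\sum_{k\ge1}m_kt^k$ be the convergent solution of $m=Kt/(1-30Km)$.

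We show by induction that
\[
|U_k|\le m_k\,k!\,k^{-2}d^{2-2k}.
\]
This bound implies that the derivatives of $U_k$ of order at most two are at most $30m_kk!\,d^{-2k}$. Suppose it holds up to $k$. We have $k_1!\cdots k_l!\le k!$ whenever $k_1+\dots+k_l=k$. So the coefficient of $t^k$ in $\Phi(x,U,\partial U,\partial^2U)$ is at most $k!\,d^{-2k}m_{k+1}$. This coefficient is $(k+1)U_{k+1}$, which gives the bound for $k+1$.
\end{proof}

\begin{lemma}\label{tame}
Tame series include convergent series and form an algebra closed under differentiation. If $f$ and $h$ are tame and $h(0)=0$, then $f\circ h$ is tame. If also $h'(0)\ne0$, the compositional inverse of $h$ is tame. In particular, all powers of a tame series with nonzero constant term are tame.
\end{lemma}

\begin{proof}
The statements on convergent series, sums and derivatives are clear. Let $f=\sum c_jt^j$ be tame, and let $f_k$ be its Taylor polynomial of degree $k$. For every $M$ and $\e$, and for $j\le k$, we have $|c_j|(M/k)^j\le K_\e(\e M)^j$. Applying this to $f''$, we see that $f_k=c_0+c_1t+O(|t|^2)$ on $|t|<M/k$, uniformly in $k$.

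Conversely, suppose that for every $M$ and all large $k$ there is a holomorphic function on $|t|<M/k$ with the same $k$-jet as $f$, bounded independently of $k$. Then $|c_k|\le K_M(k/M)^k$, so $f$ is tame.

For large $k$, the functions $f_kh_k$ and $f_k\circ h_k$ are bounded on $|t|<M/k$. So is $h_k^{-1}$ when $h'(0)\ne0$, by Rouch\'e's theorem. These functions have the required $k$-jets, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} H. Alencar, M. Batista and G. Silva Neto, \emph{Asymptotically conical shrinking ends of the $r$-mean curvature flow: rotational construction and uniqueness}, arXiv:2610.14227.

\bibitem{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{B} J. Bernstein, \emph{Asymptotic structure of almost eigenfunctions of drift Laplacians on conical ends}, Amer. J. Math. 142 (2020), 1897--1929.

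\bibitem{CS} P.-Y. Chang and J. Spruck, \emph{Self-shrinkers to the mean curvature flow asymptotic to isoparametric cones}, arXiv:1510.07183.

\bibitem{CT} O. Costin and S. Tanveer, \emph{Nonlinear evolution PDEs in $\R^+\times\C^d$: existence and uniqueness of solutions, asymptotic and Borel summability properties}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 795--823.

\bibitem{EPS} J. Escher, J. Pr\"uss and G. Simonett, \emph{A new approach to the regularity of solutions for parabolic equations}, in Evolution Equations, Dekker, New York, 2003.

\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{KKM} N. Kapouleas, S. J. Kleene and N. M. M\o ller, \emph{Mean curvature self-shrinkers of high genus: non-compact examples}, J. Reine Angew. Math. 739 (2018), 1--39.

\bibitem{K} I. Khan, \emph{Uniqueness of asymptotically conical higher codimension self-shrinkers and self-expanders}, 2023.

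\bibitem{KM} S. J. Kleene and N. M. M\o ller, \emph{Self-shrinkers with a rotational symmetry}, Trans. Amer. Math. Soc. 366 (2014), 3943--3963.

\bibitem{KW} B. Kotschwar and L. Wang, \emph{Isometries of asymptotically conical shrinking Ricci solitons}, arXiv:1901.00044.

\bibitem{L} F. Leja, \emph{Sur les suites de polyn\^omes born\'ees presque partout sur la fronti\`ere d'un domaine}, Math. Ann. 108 (1933), 517--524.

\bibitem{LMS} D. A. Lutz, M. Miyake and R. Sch\"afke, \emph{On the Borel summability of divergent solutions of the heat equation}, Nagoya Math. J. 154 (1999), 1--29.

\bibitem{N} E. Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959), 572--615.

\bibitem{P} J. Park, \emph{Foliation by bi-rotational self-shrinkers in Euclidean space}, arXiv:2608.11046.

\bibitem{W} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014), 613--638.

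\bibitem{Z} M. Zerner, \emph{Domaines d'holomorphie des fonctions v\'erifiant une \'equation aux d\'eriv\'ees partielles}, C. R. Acad. Sci. Paris S\'er. A 272 (1971), 1646--1648.

\end{thebibliography}

\end{document}
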